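\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\EH}{\mathrm{EH}}
\newcommand{\SFH}{\mathrm{SFH}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\Int}{\operatorname{int}}

\newtheorem{thm-main}{Theorem}
\newtheorem{cor-main}[thm-main]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bennequin-sharp knots without Legendrian ribbons]{Bennequin-sharp transverse knots that bound no Legendrian ribbon}
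\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every tight contact three-manifold contains transverse knots that achieve equality in the Bennequin-Eliashberg bound but are not strongly quasipositive in any compatible open book. This disproves a conjecture stated by Hayden and by Ito and Kawamuro, even in the standard three-sphere, where Iida and Suzuki recently proved its analogue for smooth link types. We also show that the smooth analogue fails in the Stein fillable three-torus.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

If $K$ is a transverse link with Seifert surface $\Sigma$ in a tight contact 3-manifold $(Y,\xi)$, then its self-linking number obeys the Bennequin-Eliashberg bound \cite{Ben83,Eli92}
\begin{equation}\label{eq:be}
\slk(K,[\Sigma])\le -\chi(\Sigma).
\end{equation}
We call $\Sigma$ and $K$ \textbf{sharp} when equality holds. The basic examples are the strongly quasipositive braids. Extending work of Baader and Ishikawa \cite{BI09} in $S^3$, Hayden \cite[Theorem~1]{Hay17} proved that a transverse link is strongly quasipositive in a compatible open book exactly when it bounds a Legendrian ribbon. It has long been expected that sharpness is a third equivalent condition.

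\begin{conj*}[{\cite[Conjecture~4.1]{Hay17}, \cite[Conjectures~2 and~2$'$]{IK17}}]
Every sharp transverse link in a tight contact 3-manifold is transversely isotopic to a strongly quasipositive braid.
\end{conj*}

Ito and Kawamuro trace the case of $S^3$ to Etnyre, Hedden, Rudolph and Van Horn-Morris, among others. The conjecture holds for fibered links in the absence of Giroux torsion \cite{Hed10,EVHM11,Hay17}, and in $S^3$ for 3-braids and for braids with fractional Dehn twist coefficient greater than one \cite{IK17}. Giroux torsion has been recognized as an obstacle, and Baker and Onaran \cite{BO23} state a version that excludes it. The strongest positive result is a recent theorem of Iida and Suzuki \cite{IS26}: every sharp surface in $(S^3,\xi_\st)$ is \emph{smoothly} isotopic to a quasipositive surface. As they point out, their isotopy need not preserve the transverse type of the boundary.

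We show that the conjecture is false in every manifold to which it refers.

\begin{thm-main}\label{thm:main}
Let $(Y,\xi)$ be any closed tight contact 3-manifold and let $g\ge4$. There is a transverse knot $K\subset Y$ that bounds a sharp surface of genus $g$ but bounds no Legendrian ribbon. In particular, $K$ is not strongly quasipositive with respect to any open book supporting $\xi$. In $(S^3,\xi_\st)$, the knot can be taken to be hyperbolic.
\end{thm-main}

Since $\xi_\st$ has no Giroux torsion, the version in \cite{BO23} fails as well. So do Conjectures~1 and~3 of \cite{IK17}, which predict that transverse links bound Bennequin surfaces of minimal genus.

\begin{cor-main}\label{cor:bennequin}
For each $g\ge4$ there is a hyperbolic transverse knot of genus $g$ in $(S^3,\xi_\st)$ such that no braid in its transverse isotopy class bounds a Bennequin surface of genus $g$.
\end{cor-main}

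One could still hope that the smooth statement of Iida and Suzuki extends to other contact manifolds, at least to fillable ones. It does not. Let $\xi_T=\ker(\cos z\,dt+\sin z\,dy)$ be the Stein fillable contact structure on $T^3=(\rr/2\pi\zz)^3$.

\begin{thm-main}\label{thm:torus}
There is a hyperbolic knot type in $(T^3,\xi_T)$ that has a sharp transverse representative but no strongly quasipositive representative.
\end{thm-main}

Both theorems rest on the following observation. A nonseparating curve on a Legendrian ribbon can be made Legendrian, with its surface framing, in the complement of the boundary of the ribbon. A sharp surface may instead contain a folded annulus, and a curve that crosses the fold falls short of this framing by one. We show that the loss can be unavoidable. We then attach bands until the surface is the only possible ribbon.

For Theorem~\ref{thm:main}, the loss is detected by sutured Floer homology. A fold can be removed by changing the contact structure in either of two ways, and a relation of Honda, Kazez and Mati\'c \cite{HKM08} expresses the original contact class as the sum of the two new ones. This use of their relation is the key step in \cite{IS26}, where it shows that at least one of the two terms is nonzero. We arrange that \emph{both} terms are nonzero in the knot complement, and that a surgery separates them into different $\spinc$ structures. The uniqueness argument combines a theorem of Myers \cite{Mye93} with a distance estimate in the style of Hartshorn \cite{Har02} and Scharlemann \cite{Sch06}. The proof of Theorem~\ref{thm:torus} uses no Floer theory.

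\subsection*{Organization} Section~\ref{sec:prelim} collects background on ribbons, circle-invariant contact structures and the sutured contact invariant. Theorem~\ref{thm:main} is proven in \S\ref{sec:main}, and Corollary~\ref{cor:bennequin} and Theorem~\ref{thm:torus} in \S\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

Contact structures are positive and cooriented, and $Y$ is closed and connected. Seifert surfaces are oriented and have no closed components. We use convex surface theory as in \cite{Hon00}.

\subsection{Ribbons and bands}\label{subsec:bands}

A \textbf{Legendrian ribbon} is a surface with transverse boundary that is tangent to $\xi$ exactly along a Legendrian graph, and that retracts onto this graph along its characteristic foliation. Transverse isotopies extend to contact isotopies, so by \cite[Theorem~1]{Hay17} every strongly quasipositive transverse link is itself the boundary of a ribbon.

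\begin{lemma}\label{lem:ribbon}
Let $R$ be a Legendrian ribbon with boundary $K$ in a tight contact manifold $(Y,\xi)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $R$ is sharp and incompressible.
\item Every nonseparating simple closed curve on $R$, with its surface framing, is isotopic in $Y\setminus K$ to a Legendrian knot with its contact framing.
\end{enumerate}
\end{lemma}

\begin{proof}
Sharpness is recalled in \cite[\S4.1]{Hay17}. A compression would give a homologous surface with larger Euler characteristic and no sphere components. This contradicts \eqref{eq:be} together with Eliashberg's bound $|\langle e(\xi),[F]\rangle|\le-\chi(F)$ for closed surfaces $F$ of positive genus \cite{Eli92}.

For (b), take a standard neighborhood of the core graph of $R$ that misses $K$. Its boundary is convex, and the positive region is a parallel copy of $R$. The curve is nonisolating there, so Legendrian realization \cite[Theorem~3.7]{Hon00} applies.
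\end{proof}

Let $\Sigma$ be a surface with positively transverse boundary in $(Y,\ker\alpha)$. We call $\Sigma$ \textbf{Liouville} if $d(h\,\alpha|_\Sigma)>0$ for some positive function $h$. Equivalently, some Reeb field is positively transverse to $\Sigma$. For a Legendrian curve on a Liouville surface, the contact and surface framings agree.

Suppose that $\ell$ is a Legendrian arc that meets $\Sigma$ only at its endpoints, which lie on $\partial\Sigma$, and that $\ell$ prolongs leaves of the characteristic foliation there. Then $\ell$ has a neighborhood modeled on a neighborhood of the segment $\{x=z=0,\ |y|\le1\}$ in
\begin{equation}\label{eq:band}
\big(\rr^3,\ \ker(dz+2x\,dy+y\,dx)\big),
\end{equation}
with $\Sigma$ corresponding to $\{z=0,\ |y|\ge1\}$. We attach a \textbf{Legendrian band} along $\ell$ by adding the strip $\{z=0,\ |x|\le\epsilon,\ |y|\le1\}$ and rounding corners. The new boundary is again positively transverse. By Legendrian approximation, any band attached compatibly with the orientation of $\Sigma$ becomes isotopic to a Legendrian band after some full twists are added to it.

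\begin{lemma}\label{lem:band}
Attaching a Legendrian band preserves sharpness, and it preserves the Liouville property.
\end{lemma}

\begin{proof}
The band contains one singular point, a positive saddle, so it raises both $\slk$ and $-\chi$ by one. For the second claim, let $\lambda=2x\,dy+y\,dx$. Extend $h$ slightly into the band so that $d(h\lambda)>0$, and choose a constant $C>h$. Let $\rho(|y|)$ rise from $0$ to $1$ just inside the ends of the band, so that it is nondecreasing along the characteristic flow. Then
\[
d\big(((1-\rho)h+\rho C)\lambda\big)=(1-\rho)\,d(h\lambda)+\rho C\,d\lambda+(C-h)\,d\rho\wedge\lambda>0. \qedhere
\]
\end{proof}

A \textbf{ruled annulus} is an embedded annulus $[s_0,s_1]\times S^1$ on which a contact form restricts to $u(s)\,d\tau$, where $u$ has simple zeros and $u(s_0)<0<u(s_1)$. The arcs on which $\tau$ is constant are Legendrian and are called \textbf{rulings}. The boundary is positively transverse. The nowhere zero section $\partial_s$ of $\xi$ shows that $\slk=0$, so a ruled annulus is sharp. If $u$ has one zero, then a positive multiple of $u$ has positive derivative and the annulus is Liouville. If $u$ has three zeros, we call the annulus \textbf{folded}.

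\subsection{Circle-invariant contact structures}\label{subsec:invariant}

Let $B$ be an oriented surface with a function $u$ and a 1-form $\beta$. The form $u\,dt+\beta$ on $S^1\times B$ is contact exactly when
\begin{equation}\label{eq:contact}
u\,d\beta+\beta\wedge du>0.
\end{equation}
Its \textbf{dividing set} is $\Gamma=\{u=0\}$, and we write $B_\pm=\{\pm u\ge0\}$. We use three standard facts; see \cite{Lut77,Gir01}.

\begin{enumerate}[label=(I\arabic*)]
\item\label{I:extend} Fix $u$ with $0$ as a regular value. A solution $\beta$ of \eqref{eq:contact} given near the boundary of a compact surface extends over the surface, provided that every component of $\{u\ne0\}$ is adjacent to $\Gamma$.
\item\label{I:unique} Condition \eqref{eq:contact} is convex in $\beta$. Hence, if $B$ is a torus and $\Gamma$ consists of two parallel essential curves, the contact manifold is $(T^3,\xi_T)$.
\item\label{I:euler} Suppose two invariant contact structures over a disk $B$ agree near the boundary. The difference of their Euler classes, evaluated on the meridian disk, is the difference of the numbers $\chi(B_+)-\chi(B_-)$.
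\end{enumerate}

Let $a\subset B$ be an arc from $\{u<0\}$ to $\{u>0\}$ that is tangent to $\ker\beta$ wherever it crosses $\Gamma$. Then $\beta/u$ restricts to a smooth form $dk$ on $a$. With $\tau=t+k$, the preimage $S^1\times a$ is a ruled annulus.

\subsection{The sutured contact invariant}\label{subsec:sutured}

We use sutured Floer homology with coefficients in $\zz/2$, where it is natural by \cite{JTZ21}. Let $(M,\eta)$ be a compact connected contact manifold with nonempty convex boundary and dividing set $\Gamma$. Honda, Kazez and Mati\'c \cite{HKM09} define a class $\EH(\eta)\in\SFH(-M,-\Gamma)$ with the following properties.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:basic} The class is unchanged by isotopy of $\eta$ rel boundary, and it lies in the summand of the relative $\spinc$ structure determined by $\eta$ \cite{HKM09,Juh16}.
\item\label{F:embed} If $(M,\eta)$ embeds in a closed Stein fillable contact manifold, then $\EH(\eta)\ne0$ \cite[Theorem~4.5]{HKM09}, \cite{OS05}.
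\item\label{F:cut} Let $S\subset M$ be a properly embedded convex surface with Legendrian boundary whose dividing set is \textbf{$\partial$-parallel}, meaning that it consists of arcs cutting off disjoint half-disks. If the contact manifold obtained by cutting along $S$ has nonzero invariant, then $\EH(\eta)\neq0$ \cite[Theorem~6.2]{HKM09}.
\item\label{F:surgery} A framed knot $\Lambda\subset\Int M$ determines a linear map $\Psi\colon\SFH(-M,-\Gamma)\to\SFH(-\widehat M,-\Gamma)$, where $\widehat M$ is the result of $+1$ surgery relative to the framing. If $\Lambda$ is Legendrian for $\eta$ and the framing is the contact framing, then $\Psi(\EH(\eta))=\EH(\widehat\eta)$, where $\widehat\eta$ is the result of contact $(+1)$-surgery \cite[Theorem~11.24]{Juh16}. The map $\Psi$ is a smooth cobordism map and does not depend on $\eta$.
\end{enumerate}

For the last property, mark six points $p_1,p_2,p_3,q_3,q_2,q_1$ in cyclic order on the boundary of a disk $D$, and consider the chord diagrams
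\[
\Gamma_0=\{p_1q_1,\,p_2q_2,\,p_3q_3\},\quad
\Gamma_1=\{p_1p_2,\,p_3q_1,\,q_2q_3\},\quad
\Gamma_2=\{p_2p_3,\,p_1q_3,\,q_1q_2\}.
\]

\begin{enumerate}[label=(F\arabic*),start=5]
\item\label{F:triple} Let $N=S^1\times D\subset\Int M$. Suppose that $\eta_0,\eta_1,\eta_2$ agree outside a compact subset of $\Int N$ and are circle-invariant on $N$, with dividing sets $\Gamma_0,\Gamma_1,\Gamma_2$. Then $\EH(\eta_0)=\EH(\eta_1)+\EH(\eta_2)$.
\end{enumerate}
For $M=N$ this is the bypass relation of \cite{HKM08}; see also \cite[Proposition~2.6]{Mat10}. The general case follows by applying the linear gluing map of \cite[Theorem~1.1]{HKM08} (see also \cite{JZ20}), which preserves contact classes.

The next lemma lets us apply \ref{F:cut} to Liouville surfaces.

\begin{lemma}\label{lem:approx}
Let $\Sigma$ be a Liouville surface with connected boundary $K$, and let $U$ be a neighborhood of $K$. An isotopy supported in $U$ carries $\Sigma$ to a convex surface with Legendrian boundary whose dividing set is $\partial$-parallel and contained in $U$.
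\end{lemma}

\begin{proof}
Choose coordinates near $K$ in which $\alpha=d\theta+x\,dy$ and $\Sigma=\{y=0,\ x\ge0\}$. Here the Liouville condition reads $\partial_xh<0$, so we may modify $h$ to equal $1/x$ for small $x>0$. The Reeb field of $h\alpha$ then equals $\partial_y$ near $K$. It extends to a contact vector field transverse to a slight enlargement of $\Sigma$, with dividing set $\{x=0\}$.

For large $n$, put $\epsilon=\sqrt{2/n}$ and consider the Legendrian curve
\[
L(r)=(\theta,x,y)=\Big(r+\tfrac1{2n}\sin 2nr,\ \epsilon\cos nr,\ -\epsilon\sin nr\Big).
\]
It projects to an embedded curve in the $(\theta,x)$-annulus that crosses $\{x=0\}$ transversely in $2n$ points. So $L$ lies on a graph $y=G(\theta,x)$ with $|G|\le\epsilon$ and with $G$ supported in $\{|x|\le2\epsilon\}$. This graph is transverse to $\partial_y$, with dividing set $\{x=0\}$. Replace the collar of $\Sigma$ by the part of the graph on the side of $L$ where $x$ is larger.
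\end{proof}

\section{From folded annuli to knots without ribbons}\label{sec:main}

We first build sharp surfaces in $S^3$ that contain a fold, and show that a curve crossing the fold cannot be made Legendrian with its surface framing. We then make the surface unique.

\subsection{A folded Seifert surface}\label{subsec:surface}

The free circle action $(z_1,z_2)\mapsto(e^{it}z_1,e^{-it}z_2)$ on $S^3$ preserves the standard contact form. The quotient is $S^2$, and $u=|z_1|^2-|z_2|^2$, so the dividing set is the equator. Identify the complement of one point $\infty$ of the equator with $\rr^2$, so that the equator is the horizontal axis and $u>0$ above it.

Let $a$ be the graph of the sine function over $[-1,2\pi+1]$. Let $a_1$ and $a_2$ be short vertical segments, disjoint from $a$, centered at
\[
y_1=(\pi/2,0)\quad\text{and}\quad y_2=(3\pi/2,0).
\]
After a small adjustment at the crossings with the axis, the preimages of these three arcs are ruled annuli $A$, $A_1$, $A_2$. The annulus $A$ is folded, and $A_1,A_2$ are Liouville.

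Close up one ruling of $A$ to a Legendrian knot $\Lambda$, using an arc $\ell$ whose interior misses the three annuli, and attach a Legendrian band along $\ell$. Let $f\in\zz$ be the framing of $\Lambda$ induced by the resulting surface. Stabilizing $\ell$ lowers $f$ by one, so we may assume that
\begin{equation}\label{eq:f}
f\le-4 .
\end{equation}

Throughout \S\ref{subsec:surface} and \S\ref{subsec:obstruction}, let $\Sigma$ be \emph{any} surface with connected boundary $K$ that is obtained from this one by attaching further Legendrian bands. By Lemma~\ref{lem:band}, $\Sigma$ is sharp. The curve $\Lambda$ is nonseparating in $\Sigma$, because it meets the core of $A$ once.

Choose a thin disk $D$ around a subarc of $a$ that contains the three crossings, so that $a\cap D$ is a diameter and the solid torus $N=S^1\times D$ meets $\Sigma$ only in the interior of $A$. The equator meets $D$ in the diagram $\Gamma_0$, where $p_i$ lies above the sine curve and $q_i$ lies below it. Outside $D$, the equator consists of three arcs:
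\begin{equation}\label{eq:outside}
q_1q_2\ \text{ through } y_1,\qquad p_2p_3\ \text{ through } y_2,\qquad p_1q_3\ \text{ through }\infty .
\end{equation}
Write $\xi_0=\xi_\st$. The fold can be removed in two ways.

\begin{lemma}[Unfolding]\label{lem:unfold}
There are contact structures $\xi_1,\xi_2$ on $S^3$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each $\xi_i$ agrees with $\xi_0$ outside a compact subset of $\Int N$, and is circle-invariant on $N$ with dividing set $\Gamma_i$.
\item $\xi_1$ and $\xi_2$ agree near $\Sigma$. For both, $\Sigma$ is Liouville and $\Lambda$ is Legendrian with contact framing $f$.
\item Every compact subset of $(S^3,\xi_i)$ that misses the fibers over $y_1$ and $y_2$ has a neighborhood that embeds in $(T^3,\xi_T)$.
\item The contact structures obtained from $\xi_1$ and $\xi_2$ by contact $(+1)$-surgery on $\Lambda$ have different Euler classes.
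\end{enumerate}
\end{lemma}

\begin{proof}
Trivialize the bundle over $D$ so that $\beta$ vanishes on the tangent lines of $a$. Keeping $(u,\beta)$ fixed near $\partial D$, redefine it near $a\cap D$ so that $u$ has a single simple zero $m$ on $a$ and $\beta$ still vanishes on the tangent lines of $a$. Condition \eqref{eq:contact} can be met along $a$: near $m$ choose the normal component of $\beta$, and elsewhere choose the normal derivative of its tangential component.

The arc $a$ cuts $D$ into an upper half $D^{\mathrm{up}}$ and a lower half $D^{\mathrm{low}}$. By \ref{I:extend}, we can extend the contact form over the two halves with the following dividing sets:
\[
\begin{array}{c|cc}
 & D^{\mathrm{up}} & D^{\mathrm{low}}\\ \hline
\xi_1 & p_1p_2,\ \ p_3m & mq_1,\ \ q_2q_3\\
\xi_2 & p_2p_3,\ \ p_1m & mq_3,\ \ q_1q_2
\end{array}
\]
This gives (a). For both structures, $A$ is a ruled annulus with the original rulings and only one zero. The bands miss $N$, so they are still Legendrian bands. Thus (b) follows from Lemma~\ref{lem:band}.

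For (c), use \eqref{eq:outside} to read off the dividing sets on $S^2$. For $\xi_1$ it is a single circle through $y_1$ and $y_2$. For $\xi_2$ it consists of a circle through $y_1$, a circle through $y_2$, and a third circle separating these two. Remove small disks about $y_1$ and $y_2$. The bundle is trivial over the remaining annulus. Close this annulus up to a torus by gluing in a second annulus with two spanning dividing arcs, matching the signs of $u$, and extend the contact form by \ref{I:extend}.

For $\xi_1$, the dividing set of the torus consists of two curves that run once through the new annulus. For $\xi_2$, the circles through $y_1$ and $y_2$ merge into one curve, and the third circle becomes essential. In both cases there are exactly two curves and one of them is essential. Together they bound $\{u\ge0\}$, so they are parallel. Now apply \ref{I:unique}.

For (d), note that the four arcs of $\partial D^{\mathrm{up}}$ cut out by $m,p_1,p_2,p_3$ have signs $-,+,-,+$ in this order. So $\chi_+-\chi_-$ on $D^{\mathrm{up}}$ equals $+1$ for $\xi_1$ and $-1$ for $\xi_2$. On $D^{\mathrm{low}}$ the values are reversed. Perform the surgery in a neighborhood of $\Lambda$ on which $\xi_1=\xi_2$. By \ref{I:euler}, the difference of the Euler classes is Poincar\'e dual to $\pm2([c^{\mathrm{up}}]-[c^{\mathrm{low}}])$, where $c^{\mathrm{up}}$ and $c^{\mathrm{low}}$ are fibers over interior points of the two halves. These fibers cobound an annulus in $N$ that meets $\Lambda$ once. The difference is therefore $\pm2\mu$, where the meridian $\mu$ of $\Lambda$ generates the first homology $\zz/(f+1)$ of the surgered manifold. This is nonzero by \eqref{eq:f}.
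\end{proof}

\subsection{A framing obstruction in the knot complement}\label{subsec:obstruction}

\begin{proposition}\label{prop:obstruction}
No Legendrian knot in $(S^3\setminus K,\xi_\st)$ that is smoothly isotopic to $\Lambda$ in $S^3\setminus K$ has $\tb=f$.
\end{proposition}

\begin{proof}
Suppose that $\Lambda'$ is such a knot. Choose an ambient isotopy $\psi_r$, compactly supported in $S^3\setminus K$, with $\psi_1(\Lambda)=\Lambda'$, and set $\xi'=\psi_1^*\xi_0$. Then $\Lambda$ is Legendrian for $\xi'$ with contact framing $f$. Let $U$ be a neighborhood of $K$ that misses $N$, $\Lambda$, the fibers over $y_1,y_2$, and the support of the isotopy. The structures $\xi',\xi_0,\xi_1,\xi_2$ all agree on $U$.

Since $\xi_1=\xi_2$ near $\Sigma$, one application of Lemma~\ref{lem:approx} serves for both. It gives a Legendrian knot $L\subset U$ bounding a convex surface that agrees with $\Sigma$ outside $U$. Let $E$ be the complement of a standard neighborhood of $L$ contained in $U$. After the usual adjustment near $L$, the surface meets $E$ in a surface $S$ that has Legendrian boundary and is convex for $\xi_1$ and $\xi_2$, with $\partial$-parallel dividing set contained in $U$.

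We now restrict all four contact structures to $E$. By \ref{F:basic} and \ref{F:triple},
\[
\EH(\xi')=\EH(\xi_0)=\EH(\xi_1)+\EH(\xi_2).
\]
The knot $\Lambda$ has contact framing $f$ for each of $\xi',\xi_1,\xi_2$. Applying the map $\Psi$ of \ref{F:surgery} for this framing gives
\begin{equation}\label{eq:key}
\EH(\widehat{\xi'})=\EH(\widehat\xi_1)+\EH(\widehat\xi_2)
\end{equation}
in the sutured Floer homology of the surgered manifold.

We claim that both terms on the right are nonzero. Let $M_i$ be the contact manifold obtained by cutting $(E,\xi_i)$ along $S$. It is a compact submanifold of $(S^3,\xi_i)$ that misses the fibers over $y_1$ and $y_2$, since these lie in $S$. By Lemma~\ref{lem:unfold}(c) and \ref{F:embed}, its invariant is nonzero. The Legendrian curve $\Lambda$ lies on $S$ and misses the dividing set. Contact $(+1)$-surgery on such a curve amounts to cutting along $S$ and regluing by a Dehn twist about the curve; see \cite{Avd21}. So $\widehat\xi_i$ is also obtained from $M_i$ by gluing along a convex surface with $\partial$-parallel dividing set. The claim follows from \ref{F:cut}.

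The relative $\spinc$ structures of $\widehat\xi_1$ and $\widehat\xi_2$ are different. Otherwise they would remain equal after the neighborhood of $L$ is glued back in, contrary to Lemma~\ref{lem:unfold}(d). So the right side of \eqref{eq:key} has nonzero components in two different summands. The left side lies in a single summand by \ref{F:basic}, which is a contradiction.
\end{proof}

By Lemma~\ref{lem:ribbon}(b), no Legendrian ribbon bounded by $K$ is isotopic to $\Sigma$ in the exterior of $K$. But $K$ may have other Seifert surfaces, and we must rule these out.

\subsection{Making the surface unique}\label{subsec:unique}

\begin{proposition}\label{prop:unique}
Let $\Sigma'\subset(Y,\xi)$ be a Seifert surface of positive genus for a transverse knot. One can attach two Legendrian bands to $\Sigma'$ so that the resulting surface $\Sigma$ has connected boundary $K$, and
\begin{enumerate}[label=\textup{(\alph*)}]
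\item every incompressible Seifert surface $S$ for $K$ with $\chi(S)\ge\chi(\Sigma)$ is isotopic to $\Sigma$ in the exterior of $K$;
\item $K$ is hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a complement with few surfaces.} Attach two smooth bands to $\Sigma'$, compatibly with the orientation and with their feet alternating along $\partial\Sigma'$. The resulting surface $\Sigma''$ has connected boundary. A regular neighborhood $W$ of $\Sigma''$ is obtained from a regular neighborhood $W'$ of $\Sigma'$ by adding two 1-handles, with meridians $m_1$ and $m_2$. By \cite[Theorem~1.1]{Mye93}, the cores of the bands can be chosen so that $X=Y\setminus\Int W$ is irreducible, $\partial$-irreducible, atoroidal and anannular. Put $F=\partial X$ and $k=-\chi(\Sigma'')$.

Call a connected orientable surface in $X$ \emph{essential} if it is incompressible, $\partial$-incompressible and not $\partial$-parallel. A manifold with the properties of $X$ contains only finitely many isotopy classes of essential surfaces with $\chi\ge-k$; see \cite{JO84} and \cite[Chapter~6]{Mat07}. Their boundary curves form a finite set $\mathcal B$ of vertices in the curve graph of $F$.

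\smallskip
\emph{Step 2: choosing the bands.} Let $C=W\setminus\Int W'$, and call a curve on $F$ a meridian if it is essential and bounds a disk in $C$. We claim that every essential curve on $F$ intersects some meridian essentially.

Cutting $F$ along $m_1\cup m_2$ gives $\partial W'$ with four holes. For any arc joining two different holes, the curve that encloses the arc and both holes is a meridian. Such arcs fill the four-holed surface. So a curve that misses all meridians is parallel to $m_1$ or $m_2$. But the two 1-handles form a genus two handlebody summand of $C$, in which each $m_i$ crosses another meridian essentially. This proves the claim.

It follows that the twists along meridian disks generate an infinite irreducible subgroup of the mapping class group of $F$. By \cite{Iva92}, some product $\phi\colon W\to W$ of these twists is pseudo-Anosov on $F$. Note that $\phi$ is the identity on $W'$. By \cite[Proposition~4.6]{MM99}, the curves $\phi^n(m_1)$ leave every bounded subset of the curve graph.

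The surface $\phi^n(\Sigma'')$ is again $\Sigma'$ with two bands attached. Replace these by Legendrian bands and call the result $\Sigma$. Up to isotopy, this only adds full twists to the bands. So we may identify $W$ with $\Sigma\times[-1,1]$ in such a way that the curve $\gamma=\partial\Sigma\times\{0\}\subset F$ meets $\phi^n(m_1)$ in two points, whatever the number of added twists. Since $F$ has genus at least four, these two curves are at distance at most two. We fix $n$ so large that $\gamma$ has distance greater than $k+1$ from every element of $\mathcal B$.

\smallskip
\emph{Step 3: surfaces whose boundary misses $\gamma$.} Let $Q\subset X$ be connected, orientable and incompressible, with $\chi(Q)\ge-k$. Suppose that $\partial Q$ is nonempty, essential in $F$, and can be isotoped off $\gamma$. We claim that $Q$ is $\partial$-parallel.

Suppose not. If $Q$ is $\partial$-compressible, then a $\partial$-compression gives an incompressible surface with one or two components. If all of them were $\partial$-parallel, then $Q$ could be isotoped into a collar of $F$, and it would be $\partial$-parallel by \cite[Proposition~3.1]{Wal68}. So some component $Q'$ is not $\partial$-parallel. It is not a disk, its boundary is essential and can be isotoped off $\partial Q$, and $\chi(Q')\ge\chi(Q)+1$. After at most $k$ such steps we reach an essential surface. This places $\gamma$ within distance $k+1$ of $\mathcal B$, a contradiction.

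\smallskip
\emph{Step 4: proof of \textup{(a)}.} Cutting the exterior of $K$ along $\Sigma$ gives $X$, and $F$ is the union of two copies $\Sigma_\pm$ of $\Sigma$ and an annulus with core $\gamma$. Hence $\Sigma$ is incompressible and the exterior is irreducible. The boundaries of $S$ and $\Sigma$ have the same slope. Isotope $S$ so that the boundaries are disjoint and $S\cap\Sigma$ has as few circles as possible. These circles are essential in both surfaces. We may take $\partial S=\gamma$.

Each component of $S\cap X$ is incompressible and has $\chi\ge\chi(S)\ge-k$, so it is $\partial$-parallel by Step~3. Choose a component $Q$ whose region of parallelism is innermost, and let $Q^*\subset F$ be the subsurface to which it is parallel. The interior of $Q^*$ misses $S$, and in particular it misses $\gamma$. So $Q^*$ lies on one side of $\gamma$. If $S\cap\Sigma$ were nonempty, then $\partial Q$ would contain one of its circles, and pushing $Q$ across the region of parallelism and through $\Sigma$ would reduce the intersection. Therefore $S\cap\Sigma$ is empty, and $S=Q$ is parallel to $\Sigma_+$ or $\Sigma_-$.

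\smallskip
\emph{Step 5: proof of \textup{(b)}.} Let $T$ be an incompressible torus in the exterior that meets $\Sigma$ minimally. It does meet $\Sigma$, because $X$ is atoroidal. The components of $T\cap X$ are incompressible annuli, so each is parallel to an annulus in $F$. By minimality, all of these annuli in $F$ contain $\gamma$. Then $T$ lies in a collar of the boundary of the exterior and is $\partial$-parallel. The exterior is not Seifert fibered, since otherwise $\Sigma$ would be horizontal and $X$ would be an $I$-bundle. Thurston's hyperbolization theorem now applies.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $S^3$]
The surface $A\cup A_1\cup A_2$ has six boundary components, and the band along $\ell$ joins two of them. Attach four more Legendrian bands, each joining two different boundary components. This gives a surface of genus three with connected boundary. Raise the genus to $g-1$ with further pairs of Legendrian bands, and then apply Proposition~\ref{prop:unique}. We obtain a sharp surface $\Sigma$ of genus $g$ as in \S\ref{subsec:surface}, whose boundary $K$ is hyperbolic.

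Suppose that $K$ bounds a Legendrian ribbon $R$. By Lemma~\ref{lem:ribbon}(a), $R$ is incompressible and $\chi(R)=-\slk(K)=\chi(\Sigma)$. So $R$ is isotopic to $\Sigma$ in the exterior of $K$. The isotopy carries $\Lambda$ to a nonseparating curve on $R$ with surface framing $f$. By Lemma~\ref{lem:ribbon}(b), $\Lambda$ is isotopic in $S^3\setminus K$ to a Legendrian knot with $\tb=f$. This contradicts Proposition~\ref{prop:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in general]
The surface $\Sigma$ just constructed lies in a Darboux ball in $S^3$. Embed this ball in $(Y,\xi)$ and call its image $P_0$. Then $\Sigma$ is sharp in $Y$.

Call a submanifold $P\subset Y$ \emph{admissible} if it contains $K$ in its interior and is diffeomorphic to $S^3$ with finitely many open balls removed. Capping off $(P,\xi)$ with standard balls preserves tightness \cite{Col97}. By the uniqueness of tight contact structures on $S^3$ and on the ball \cite{Eli92}, $(P,\xi)$ therefore embeds in $(S^3,\xi_\st)$, and any two embeddings differ by a contactomorphism of $S^3$. Call $P$ \emph{good} if the image of $K$ bounds a Legendrian ribbon in $S^3$. If $P\subset P'$ are both admissible, then restricting an embedding shows that one is good exactly when the other is. We have shown that $P_0$ is not good.

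Suppose that $K$ bounds a Legendrian ribbon $R$ in $Y$, and let $P$ be admissible with $\partial P$ transverse to $R$. Each circle of $R\cap\partial P$ is null-homotopic in $Y\setminus K$. Since $R$ is incompressible, each circle bounds a disk in $R$. Let $\Delta\subset R$ be an innermost such disk. If $\Delta\subset P$, cut $P$ along $\Delta$ and keep the piece containing $K$. Otherwise, add a neighborhood of $\Delta$ to $P$. Either way we obtain an admissible submanifold that is nested with $P$ and whose boundary meets $R$ in fewer circles.

Starting from $P_0$, we arrive at an admissible $P$ that is not good and whose boundary misses $R$. But $R$ is connected, so it lies in $P$, and then $P$ is good. This contradiction completes the proof.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Bennequin surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:bennequin}]
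Let $K\subset S^3$ be the knot of Theorem~\ref{thm:main}, so that $\slk(K)=2g-1$ and $K$ has genus $g$. Suppose that a braid in its transverse isotopy class bounds a Bennequin surface $S$ with $b$ negative bands. Then $\slk(K)=-\chi(S)-2b$. If $S$ has genus $g$, then $b=0$ and the braid is strongly quasipositive, which is impossible.
\end{proof}

\begin{remark}
By \cite{IS26}, the smooth knot type of $K$ does have a strongly quasipositive representative, and this also has self-linking number $2g-1$. So these knot types are transversely nonsimple, and strong quasipositivity itself distinguishes two representatives of maximal self-linking number.
\end{remark}

\subsection{Smooth knot types in the three-torus}

In $(T^3,\xi_T)$ we can replace Proposition~\ref{prop:obstruction} by a bound that does not refer to $K$. Consider a Legendrian knot that is smoothly isotopic to a linear curve of class $(c_t,c_y,c_z)$. Kanda \cite{Kan97} showed that its twisting, measured against an incompressible torus containing it, is at most $-|c_z|$; see also \cite{Ghi04}.

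\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $T\subset T^3$ be the embedded incompressible torus
\[
(t,y,z)=\big(\tau+\tfrac14\cos4s,\ \ s+\tfrac14\sin4s,\ \ 2s\big),\qquad s,\tau\in\rr/2\pi\zz .
\]
The contact form restricts to $\cos2s\,d\tau$ on $T$. So $\Lambda=\{\tau=0\}$ is Legendrian, and it is isotopic to a linear curve of class $(0,1,2)$. The annulus $A=\{\pi/2\le s\le2\pi\}\subset T$ is folded. Attach a Legendrian band to $A$ along the arc of $\Lambda$ where $0\le s\le\pi/2$. This gives a sharp once-punctured torus $\Sigma'$ that contains $\Lambda$ as a nonseparating curve.

Along $\Lambda$, the contact planes are tangent to $T$ at four points, and they turn to the left at each. So $\Lambda$ has twisting $-2$ relative to $T$. The surface $\Sigma'$ shares the three tangencies in $A$. It has one more on the band, where the model \eqref{eq:band} shows that the planes turn to the right. So $\Lambda$ has twisting $(-3+1)/2=-1$ relative to $\Sigma'$. Hence the framing of $\Lambda$ given by $\Sigma'$ is one less than the framing given by $T$.

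Apply Proposition~\ref{prop:unique} to $\Sigma'$. We obtain a sharp surface $\Sigma\supset\Sigma'$ with hyperbolic boundary $K$. Suppose that a transverse knot $K'$ smoothly isotopic to $K$ bounds a Legendrian ribbon $R$. Carry $\Sigma$, $T$ and $\Lambda$ along an ambient isotopy taking $K$ to $K'$. The plane field $\xi_T$ is trivial, so self-linking numbers do not depend on the Seifert surface, and
\[
-\chi(R)=\slk(K')\le-\chi(\Sigma).
\]
Since $R$ is incompressible, it is isotopic to $\Sigma$ by Proposition~\ref{prop:unique}(a). By Lemma~\ref{lem:ribbon}(b), $\Lambda$ is then isotopic to a Legendrian knot whose contact framing is the framing given by $\Sigma$. This knot has twisting $-1$, which contradicts Kanda's bound of $-2$.
\end{proof}

\subsection{Two questions} Our obstruction shows that every Bennequin surface for the knots of Theorem~\ref{thm:main} has a negative band, but it does not count such bands. It also does not obstruct the weaker notion of quasipositivity.

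\begin{question}
Is there a constant $b$ such that every sharp transverse knot in $(S^3,\xi_\st)$ bounds a Bennequin surface with at most $b$ negative bands?
\end{question}

\begin{question}
Is every sharp transverse link in $(S^3,\xi_\st)$ transversely isotopic to a quasipositive braid?
\end{question}

\end{document}
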